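\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bD}{\mathbb D}
\newcommand{\bL}{\mathbb L}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
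\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Lifting isogenies on Shimura varieties of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an isomorphism between the $\ell$-adic Galois representations of two algebraic points of an adjoint Shimura variety comes from an isogeny as soon as it does so modulo one prime. There is no restriction on the type, so the result applies to $E_6$, $E_7$ and mixed type $D$, where no family of motives is known. The main ingredient is a lifting theorem for weakly special subvarieties: a semisimple Lie algebra which is Hodge at one algebraic point of a $p$-adic residue disc in the $\ell$-adic tower is Hodge at every algebraic point of that disc whose Galois group preserves it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

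The theory of canonical integral models of Shimura varieties no longer depends on abelian varieties. Pappas and Rapoport \cite{PR} characterize these models by the $p$-adic shtuka which they carry. Daniels \cite{Dan} constructs that shtuka in the toral case from the Galois representations of the points alone. Bakker, Shankar and Tsimerman \cite{BST} obtain smooth canonical models for every Shimura variety at almost all primes; see also \cite{MY}. Here we use such models to study a global question: how much of a point over a number field is remembered by its Galois representation?

For the Siegel variety $\mathcal A_g$ the answer is Faltings' isogeny theorem \cite{Fal}. To compare two abelian varieties $A$ and $B$, Faltings works with quotients of $A\times B$, that is, with the larger moduli space $\mathcal A_{2g}$. No substitute for this space is known for the Shimura varieties of type $E_6$, $E_7$ or mixed type $D$. For these an isogeny theorem is available for ordinary points over finite fields \cite[Thm.~1.7]{BST}, but over number fields the isogeny conjecture is open. We show that it is equivalent to a statement about the reduction at a single prime.

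To formulate this, let $(G,X)$ be a Shimura datum with $G$ adjoint, and let $\fg=\Lie G$. Fix a prime $\ell$ and a small level $K^\ell\subset G(\bA_f^\ell)$. Let $S$ be the Shimura variety with level $K^\ell$ away from $\ell$ and infinite level at $\ell$. The group $G(\bQ_\ell)$ acts on $S$ on the right. Each $z\in S(\bC)$ determines a rational Hodge structure $\fg_z$ with
\[
\fg_z\otimes\bQ_\ell=\fg_\ell:=\fg\otimes\bQ_\ell .
\]
If $z\in S(\Qb)$, it also determines a representation $\rho_z:\Gal_F\to G(\bQ_\ell)$ for every large enough number field $F$. Hecke translation away from $\ell$ changes neither $\fg_z$ nor the germ of $\rho_z$. An \emph{isogeny} from $x$ to $y$ is an element $\tau\in G(\bQ_\ell)$ which induces an isomorphism of Hodge structures $\fg_x\to\fg_y$.

Two points of $S(\Qb)$ are \emph{congruent} at a finite place if they are joined by a $p$-adic disc in $S$ (Definition~\ref{def-cong}). This holds whenever they have the same reduction in a tower of smooth integral models with finite \'etale transition maps. Such towers exist at the primes $p\ne\ell$ treated in \cite{Kis}, and for every Shimura datum at almost all primes \cite{BST,MY}.

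\begin{introthm}\label{thm-A}
Let $x,y\in S(\Qb)$ and $\tau\in G(\bQ_\ell)$. Then $\tau$ is an isogeny from $x$ to $y$ if and only if
\begin{enumerate}
\item[(a)] $\tau\rho_x\tau^{-1}=\rho_y$ on an open subgroup of the Galois group, and
\item[(b)] at some finite place, $x$ is congruent to a Hecke translate of $y\tau$ away from $\ell$.
\end{enumerate}
In particular, two points of $S(\Qb)$ with the same Galois representation and the same reduction at one prime have the same rational Hodge structure.
\end{introthm}

Thus an isogeny modulo $p$ lifts to characteristic zero if it commutes with the global Galois action on one $\ell$-adic realization. This resembles the theorem of Serre and Tate, but it is not a local statement: for $p\neq\ell$, an open subgroup of the decomposition group acts in the same way at any two algebraic points of a residue disc. For abelian varieties such a result follows from Faltings' theorem, because $\Hom(A,B)\otimes\bQ$ is the intersection of $\Hom(A,B)\otimes\bQ_\ell$ with $\Hom(\bar A,\bar B)\otimes\bQ$. The case of interest is that of the exceptional types.

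Theorem~\ref{thm-A} is a special case of the following theorem, whose proof takes up most of the paper. We call a subspace of $\fg_\ell$ \emph{Hodge at $z$} if it is the $\bQ_\ell$-span of a sub-Hodge structure of $\fg_z$.

\begin{introthm}\label{thm-B}
Let $x,y\in S(\Qb)$ be congruent at some finite place. Let $\fn\subset\fg_\ell$ be a semisimple Lie subalgebra which is Hodge at $y$. If $\rho_x$ preserves $\fn$ on an open subgroup of the Galois group, then $\fn$ is Hodge at $x$.
\end{introthm}

A semisimple subalgebra which is Hodge at $y$ defines a weakly special subvariety through $y$. Theorem~\ref{thm-B} says that the Galois representation is the only obstruction to finding such a subvariety, with the same $\ell$-adic Lie algebra, through $x$. If $\fn$ is its own normalizer, it follows that the Mumford--Tate Lie algebra of $x$ lies in $\fn$. Theorem~\ref{thm-A} is the case of the diagonal in $S\times S$.

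The proof of Theorem~\ref{thm-B} studies the orbit $xN^+$ under the group $N^+\subset G(\bQ_\ell)$ attached to $\fn$. Every Galois conjugate of this orbit is congruent to a translate of $yN^+$, and $yN^+$ lies on subvarieties whose degree grows slowly in the tower. By the product formula, $xN^+$ therefore imposes few conditions on automorphic forms of small height and deep level (Proposition~\ref{prop-upper}). We then pass to the complex points. If $\fn$ were not rational at $x$, the orbit would spread over many sheets of the tower and would impose too many conditions (Proposition~\ref{prop-rational}). If $\fn$ were rational but not Hodge, the orbit would be dense in a real submanifold which is not algebraic, and we exclude this by extrapolation (Proposition~\ref{prop-Hodge}).

Several of the ideas have earlier sources. The determinant method goes back to Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. It was combined with large \'etale covers by Ellenberg--Lawrence--Venkatesh \cite{ELV} and Brunebarbe--Maculan \cite{BM}, in order to count integral points. Real submanifolds arise as limits of Galois orbits of Hecke points in work of Richard and Yafaev \cite{RY}, who show that they are algebraic under a Mumford--Tate hypothesis. Subvarieties defined by $\ell$-adic monodromy are studied by Kreutz \cite{Kre}. Proposition~\ref{prop-rational} uses an expansion estimate of the kind found in \cite{EM} and a Liouville argument in the spirit of the closing lemma of \cite{EMV}. Base change to a totally real field is a familiar device from the theory of canonical models \cite{Mil}.

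We do not prove the full isogeny conjecture, according to which (a) alone should imply that $x$ and $y$ are isogenous. Nor do we prove the finiteness of integral points. When the reductions of $x$ and $y$ are isogenous, $\tau$ differs from such an isogeny by an $\ell$-adic element which commutes with a power of Frobenius, and we cannot show that this element can be removed. By Theorem~\ref{thm-A} there is no further obstruction.

\subsection{Notation and conventions}
\begin{itemize}
\item We regard $\Qb$ as a subfield of $\bC$. For a place $u$ of $\Qb$, we write $\bC_u$ for the completion and $|\cdot|_u$ for the extension of the usual absolute value of $\bQ$. The group $\Gal_F=\Gal(\Qb/F)$ carries its Haar probability measure.
\item The letters $c,C$ denote positive constants which depend only on the fixed data and may change from line to line. Likewise $(c_u)$ denotes a family of constants $\ge0$, depending only on the place of $\bQ$ below $u$, and zero above almost all primes.
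\item We use the product formula in the following form. If $\alpha\in\Qb^\times$ and $|\sigma\alpha|_u\le \exp(c_uH)$ for all $\sigma\in\Gal_F$ and all $u$, then for every $u$
\begin{equation}\label{eq-product}
\int_{\Gal_F}\log|\sigma\alpha|_u\,d\sigma\ \ge\ -CH .
\end{equation}
\end{itemize}

\section{Preliminaries}

\subsection{Recollections on Shimura varieties}
Let $(G,X)$ be a Shimura datum with $G$ adjoint and $n=\dim X\ge1$. We view $G$ inside $\GL(\fg)$. We assume that $K^\ell$ preserves a lattice in $\fg\otimes\bA_f^\ell$ and acts trivially on it modulo an integer $\ge3$ prime to $\ell$. Then $KK^\ell$ is neat for every compact open $K\subset G(\bQ_\ell)$. Let $S_K$ be the canonical model of level $KK^\ell$, and let $S=\varprojlim_KS_K$. The map $S\to S_K$ is a $K$-torsor, and
\[
S(\bC)=G(\bQ)\backslash X\times G(\bA_f^\ell)/K^\ell\times G(\bQ_\ell).
\]
For $z=[h,b,g]$ we put $\fg_z=\Ad(g)^{-1}\fg$, with the Hodge structure transported from $\Ad\circ h$. The Hecke translates of $z$ away from $\ell$ are the points $[h,b',g]$.

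If $z\in S(\Qb)$ has $F$-rational image in $S_K$, then $\rho_z:\Gal_F\to K$ is defined by $\sigma z=z\rho_z(\sigma)$, as in \cite{UY}. We have $\fg_{zg}=\Ad(g)^{-1}\fg_z$ and $\rho_{zg}=g^{-1}\rho_zg$.

\begin{Def}\label{def-cong}
Let $w$ be a finite place of $\Qb$, and let $\bD$ be the closed unit disc over $\bC_w$. Points $x,y\in S(\Qb)$ are \emph{congruent at $w$} if there are a compatible system $f$ of rigid analytic maps $\bD\to S_K$ and a point $t_0$ with $0<|t_0|_w<1$ such that $f(0)=y$ and $f(t_0)=x$.
\end{Def}

\begin{lemma}
Suppose that a cofinal system of the $S_K$ has smooth separated integral models at $w$, with finite \'etale transition maps. If $x$ and $y$ extend to integral points with the same reduction in each of these models, then they are congruent at $w$.
\end{lemma}
\begin{proof}
The tubes of the common reductions are open polydiscs, and the transition maps are isomorphisms between them. Take the line through $y$ and $x$, and in it a closed disc centered at $y$ whose radius exceeds the distance to $x$.
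\end{proof}

\subsection{Automorphic forms}
We recall some facts from \cite{BB} and \cite[\S3]{Mum}. The canonical bundle $\omega$ of $S_K$ extends to an ample line bundle on the Baily--Borel compactification $S_K^*$, compatibly with change of level. The sections of $\omega^D$ on $S_K^*$ are the logarithmic $D$-canonical forms on $S_K$, and we call them \emph{forms of weight $D$ and level $K$}. They make up a finitely generated normal graded ring $\cM(K)$ over the reflex field, and $\cM(K')$ is finite over $\cM(K)$ for $K'\subset K$. The forms of positive weight which vanish on the boundary make up the ideal $\cC(K)=\bigoplus_D\cC_D(K)$ of \emph{cusp forms}.

Let $\bL\to S$ be the complement of the zero section in the total space of $\omega^{-1}$. Then $G(\bQ_\ell)$ acts on $\bL$, and forms are homogeneous functions on $\bL$. Over $\bC$, the bundle $\omega$ has the Petersson metric $\|\cdot\|$, which is invariant under $G(\bQ_\ell)$.

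We give $X$ the Bergman metric, with distinct components at infinite distance. For $z\in S_K(\bC)$, let $\eta(z)$ be the minimum of $1$ and the length of the shortest homotopically nontrivial loop through $z$.

\begin{lemma}\label{lem-analytic}
Fix the level $K$.
\begin{enumerate}
\item[(a)] A fixed cusp form $\varphi$ satisfies $\log\|\varphi(z)\|\le C-c\,\eta(z)^{-c}$.
\item[(b)] Let $0<\eta\le\eta(z)$, $T\ge1$ and $D\ge C\eta^{-3}T$. There is a complex cusp form $P$ of weight $D$ with $\|P(z)\|=1$, with $\|P\|\le2$ everywhere, and with $\|P\|\le \exp(-T)$ at distance $\ge\eta/2$ from $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Work in a small chart of a smooth toroidal compactification, with boundary $q_1\cdots q_k=0$. The Petersson metric has logarithmic growth \cite[Thm.~3.1]{Mum}, so
\[
\log\|\varphi\|\le C-\tfrac12\sum_i\log|q_i|^{-1}.
\]
By the Schwarz lemma, the distance $r$ to a fixed base point is at most $C+C\sum_i\log\log|q_i|^{-1}$. On a complete manifold of bounded curvature the injectivity radius decays at most exponentially with distance \cite[\S4]{CGT}. Hence $\eta(z)\ge c\exp(-Cr)$, and (a) follows.

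(b) Lift $z$ to $h_0\in X$. Let $\kappa$ be the Bergman kernel with second variable $h_0$, scaled to have norm $1$ at $h_0$. At distance $r$ from $h_0$ its norm is at most $\exp(-c\min(r,r^2))$. The Poincar\'e series of $\kappa^D$ is a cusp form on one component of $S_K(\bC)$, and we extend it by zero.

The lifts of $z$ are $\eta$-separated. So a ball of radius $r$ contains at most $C\eta^{-2n}\exp(Cr)$ of them, and an open ball of radius $\eta/2$ contains at most one. At any given point, the terms coming from lifts at distance $\ge\eta/2$ therefore contribute at most $C\eta^{-2n}\exp(-cD\eta^2)$. Rescaling the series gives $P$.
\end{proof}

\subsection{Reduction to the isotropic case}\label{sub-setup}

\begin{lemma}\label{lem-reduce}
It is enough to prove Theorem~\ref{thm-B} when $x=[h,b,1]$ and neither $\fg_\ell$ nor $\fn$ has an anisotropic simple factor.
\end{lemma}
\begin{proof}
Choose a totally real field $k$ such that $k\otimes\bQ_\ell$ is a field which splits $\fg_\ell$ and $\fn$. The diagonal embedding of $G$ in $\operatorname{Res}_{k/\bQ}G_k$ underlies a morphism of Shimura data. On the target we take the level defined by the extended lattice and the same congruence condition. The images of $x$ and $y$, together with $\fn\otimes k$, again satisfy the hypotheses. If $\fn\otimes k$ is spanned by a sub-Hodge structure of $\fg_x\otimes k$, then its intersection $\fn$ with $\fg_\ell$ is Hodge at $x$. Finally, we may translate $x$ and $y$ by the same element of $G(\bQ_\ell)$ and conjugate $\fn$ accordingly.
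\end{proof}

From now on $x$, $y$, $w$, $f$, $t_0$ and $\fn\ne0$ are as in Theorem~\ref{thm-B}, Definition~\ref{def-cong} and Lemma~\ref{lem-reduce}. In particular $\fg_x=\fg$.

Put $\Gamma=G(\bQ)\cap bK^\ell b^{-1}$. For $\delta\in\Gamma$, let $\disp(\delta)$ be the distance from $h$ to $\delta h$. Elements of bounded displacement are bounded in $G(\bR)$.

Fix a basis of a $\Gamma$-stable $\bZ[1/\ell]$-lattice in $\fg$. It defines $\ell$-adic sup norms $\|\cdot\|$ on all tensor constructions on $\fg_\ell$. For $g\in G(\bQ_\ell)$ and $e\ge2$ put
\[
|g|=\log_\ell\|g\|,\qquad K(e)=\{g\in G(\bQ_\ell):\|g-1\|\le\ell^{-e}\},\qquad K=K(2).
\]
For $z\in S(\bC)$ we compute $\eta(z)$ at this level $K$. Thus
\begin{equation}\label{eq-inj}
\delta\in\Gamma\cap gKg^{-1}\ \text{ and }\ \disp(\delta)<\eta(xg)\quad\Longrightarrow\quad\delta=1 .
\end{equation}

Let $N\subset G_{\bQ_\ell}$ be the connected subgroup with Lie algebra $\fn$, and let $\widetilde N$ be its simply connected cover. Let $N^+$ be the image of $\widetilde N(\bQ_\ell)$, and put
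\[
K_N=K\cap N^+,\qquad B_R=\{g\in N^+:|g|\le R\}.
\]
Fix a cocharacter $\lambda$ of $\widetilde N$ which is nontrivial in every simple factor, and let $a\in N^+$ be the image of $\lambda(\ell)$. Since $N$ is reductive, it is the stabilizer of a vector $v_0\in V\otimes\bQ_\ell$, where $V$ is a sum of tensor powers of $\fg$. We include $\bQ$ and $\fg$ among the summands of $V$.

Lift $x$ to $\tilde x\in\bL(\Qb)$. Choose a number field $F$ containing the reflex field such that the image of $\tilde x$ at level $K$ is $F$-rational and $\rho_x(\Gal_F)$ preserves $\fn$. Then conjugation by $\rho=\rho_x(\sigma)\in K$ preserves $N^+$, $K_N$ and $B_R$, and
\begin{equation}\label{eq-galois}
\sigma(\tilde xg)=\tilde x\rho g=\tilde x(\rho g\rho^{-1})\rho .
\end{equation}

\section{Automorphic forms on Hecke orbits}

\subsection{Forms of small height and deep level}
Fix forms $\varphi_i$ of level $K$ and of one positive weight $D_1$, with no common zero on $S_K^*$. For $z\in\bL(\bC_u)$ put $\|z\|_u=\max_i|\varphi_i(z)|_u^{1/D_1}$. This function is $K$-invariant.

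\begin{lemma}\label{lem-growth}
Let $\varphi$ be a fixed form over $F$, of weight $D$ and of any level. Then
\[
|\varphi(zg)|_u\le \exp\bigl(c_u(1+|g|)\bigr)\,\|z\|_u^D
\]
for all $u$, all $z\in\bL(\bC_u)$ and all $g\in G(\bQ_\ell)$.
\end{lemma}
\begin{proof}
The form $\varphi^{D_1}$ satisfies a homogeneous integral equation over the ring generated by the $\varphi_i$. This gives the case $g=1$. By the Cartan decomposition there is a finite set $\Sigma$ such that each $g$ is a product of at most $C(1+|g|)$ elements of $K\Sigma K$. Applying the case $g=1$ to the forms $z\mapsto\varphi_i(zs)$ gives $\|zs\|_u\le \exp(c_u)\|z\|_u$ for $s\in\Sigma$. Now iterate.
\end{proof}

Each cocharacter of $G_{\bQ_\ell}$ defines a projection of $\fg_\ell$ onto the sum of its positive weight spaces. The common kernel of these projections is an ideal which contains no isotropic factor, so it is zero. Choose finitely many cocharacters $\lambda_i$ whose projections are jointly injective, and put $a_i=\lambda_i(\ell)$. Fix an open normal subgroup $K_1\subset K$ contained in all the groups $a_i^{\pm1}Ka_i^{\mp1}$. For $e\ge2$ and a large fixed $e_0$, put
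\[
\Theta_e=\{a_i^j:0\le j\le e+e_0\},\qquad L_e=\bigcap_{\theta\in\Theta_e}\theta K_1\theta^{-1},\qquad d_e=[K_N:K_N\cap L_e].
\]
We write $m=|\Theta_e|$. Then $e\le m\le Ce$, and $|\theta|\le Cm$ for $\theta\in\Theta_e$. Call $a_i^j$ and $a_i^{j+1}$ \emph{adjacent}. Adjacent elements $\theta,\theta'$, in either order, satisfy
\begin{equation}\label{eq-adjacent}
\theta'K_1\theta'^{-1}\subset\theta K\theta^{-1}.
\end{equation}

\begin{lemma}\label{lem-level}
We have $K(Cm)\subset L_e\subset K(e)$.
\end{lemma}
\begin{proof}
The first inclusion is clear. If $k\in L_e$ and $j=e+e_0$, then $\Ad(a_i^{-j})\log k$ lies in the bounded set $\log K$. So the positive weight component of $\log k$ for $\lambda_i$ has norm at most $C\ell^{-j}$. By joint injectivity, $\|k-1\|\le C\ell^{-j}\le\ell^{-e}$.
\end{proof}

Fix finitely many forms over $F$, of positive weight and level $K_1$, such that each $\cC_D(K_1)$ is spanned by monomials in them. A \emph{basic form} is a product
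\[
s(z)=\prod_{\theta\in\Theta_e}P_\theta(z\theta),
\]
where each $P_\theta\in\cC_D(K_1)$ is such a monomial. It is a cusp form of weight $mD$ and level $L_e$. Let $\cE_{e,D}$ be the $F$-span of the basic forms. Then $\dim\cE_{e,D}\le(CD^n)^m$, and by Lemma~\ref{lem-growth} every basic form satisfies
\begin{equation}\label{eq-size}
|s(zg)|_u\le\exp\bigl(c_u\,mD(m+|g|)\bigr)\,\|z\|_u^{mD}.
\end{equation}
The \emph{rank} of $\cE_{e,D}$ on a subset of $S(\bC)$ is the codimension in $\cE_{e,D}\otimes_F\bC$ of the forms which vanish on that subset.

\begin{lemma}\label{lem-interp}
\leavevmode
\begin{enumerate}
\item[(a)] There is a weight $D_0$, independent of $e$, such that the points of any fiber of $S_{L_e}(\bC)\to S_K(\bC)$ impose independent conditions on $\cE_{e,D_0}$.
\item[(b)] Let $\Omega\subset G(\bQ_\ell)$ be finite, with $\eta(xg\theta)\ge\eta>0$ for all $g\in\Omega$ and $\theta\in\Theta_e$. Suppose that for distinct $g,g'\in\Omega$ there is no $\delta\in\Gamma\cap gL_eg'^{-1}$ with $\disp(\delta)<\eta/2$. If $D\ge C\eta^{-3}(m+\log|\Omega|)$, then $\cE_{e,D}$ has rank $|\Omega|$ on $x\Omega$.
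\end{enumerate}
\end{lemma}
\begin{proof}
(a) Push the ideal sheaf of the boundary forward from $S_{K_1}^*$ to $S_K^*$. Choose $D_0>0$ so that its twist by $\omega^{D_0}$ is globally generated. Given $z\in S(\bC)$ and $\theta\in\Theta_e$, we can then choose $P_\theta\in\cC_{D_0}(K_1)\otimes\bC$ which is nonzero at $z\theta$ and vanishes at the other points of $z\theta K/K_1$.

Let $k\in K\smallsetminus L_e$. Moving out from $1$ through adjacent elements and using \eqref{eq-adjacent}, we find $\theta$ with $\theta^{-1}k\theta\in K\smallsetminus K_1$. Then $P_\theta(zk\theta)=0$. So the product of the $P_\theta(\,\cdot\,\theta)$ is nonzero at $z$ and vanishes on the rest of the fiber.

(b) Let $g\neq g'$ be in $\Omega$. We claim that for some $\theta$ the points $xg\theta$ and $xg'\theta$ are at distance $\ge\eta/2$ in $S_{K_1}(\bC)$. Otherwise there are elements
\[
\delta_\theta\in\Gamma\cap g\,\theta K_1\theta^{-1}g'^{-1},\qquad\disp(\delta_\theta)<\eta/2 .
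\]
For adjacent $\theta,\theta'$, the element $\delta_{\theta'}\delta_\theta^{-1}$ lies in $g\theta K(g\theta)^{-1}$ by \eqref{eq-adjacent}, so it is trivial by \eqref{eq-inj}. Thus the $\delta_\theta$ are all equal and lie in $gL_eg'^{-1}$, contrary to the hypothesis.

Let $s_g$ be the product of the forms $P_\theta(\,\cdot\,\theta)$, where $P_\theta$ is given by Lemma~\ref{lem-analytic}(b) at the point $xg\theta$ of $S_{K_1}(\bC)$. Then $\|s_g(xg)\|=1$, and $\|s_g(xg')\|\le2^m\exp(-T)$ for $g'\ne g$. For $T=m+\log|\Omega|$ the resulting matrix is diagonally dominant.
\end{proof}

\subsection{The upper bound}
We first use the hypothesis at $y$.

\begin{lemma}\label{lem-Hilbert}
Let $K'\subset K$ be open, let $d=[K_N:K_N\cap K']$, and let $W,j\ge1$. Among the forms over $\Qb$ of weight $W$ and level $K'$, those which vanish to order $\ge j$ at every point of $yN^+$ have codimension at most $Cd(W+j)^n$.
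\end{lemma}
\begin{proof}
Write $y=[h_y,b_y,g_y]$. By hypothesis $g_yNg_y^{-1}$ comes from a semisimple $\bQ$-subgroup $N_y\subset G$ normalized by $h_y$. So $Y=N_y(\bR)^+h_y$ is a Hermitian symmetric subdomain of $X$, possibly a point. By finiteness of class numbers for the simply connected cover of $N_y$, there are finitely many $\nu_i\in N^+$ with
\[
yN^+\subset\bigcup_iY_iK_N,\qquad Y_i=[Y,b_y,g_y\nu_i].
\]
We claim that there is a constant $C_0$, independent of $K'$ and $W$, with the following property. If a form $s$ of weight $W$ and level $K'$ vanishes to order $>C_0W$ on $y\nu_iK_N$, then it vanishes on $Y_iK_N$.

To see this, let $Z$ be the quotient of $Y$ by a fixed arithmetic subgroup $\Gamma'\subset N_y(\bQ)$ which lies in $b_yK^\ell b_y^{-1}$ and in $g_y\nu_iK_N(g_y\nu_i)^{-1}$. It is a smooth variety, and its map to $S_K$ is algebraic \cite{Bor}. Fix a normal projective compactification $\bar Z$ which maps to $S_K^*$. By B\'ezout's theorem, a nonzero section of $\omega^{W'}$ on $\bar Z$ vanishes to order at most $C_0W'$ at the image of $h_y$.

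The finite \'etale cover
\[
\Gamma'\backslash\bigl(Y\times K_N/(K_N\cap K')\bigr)\longrightarrow Z
\]
maps onto the image of $Y_iK_N$ in $S_{K'}$. Suppose that $s$ is nonzero on a component of this cover, of degree $d'$. Its norm is then a nonzero section of $\omega^{Wd'}$ on $Z$, and it extends to $\bar Z$ because $s$ is integral over $\cM(K)$. But this norm vanishes to order $>C_0Wd'$ at the image of $h_y$. This proves the claim.

Next choose finitely many homogeneous derivations of $\cM(K)$, with values in $\cC(K)$, which span the tangent spaces of $\bL$ at level $K$. They extend to every $\cM(K')$. Indeed, by normality this can be checked in codimension one. There the extension is either \'etale or tamely ramified along the boundary, and along the boundary our derivations are logarithmic.

Applying fewer than $j$ of these derivations to $s$ gives forms of weight at most $W+Cj$. Suppose that $s$ vanishes to order $>j+C_0(W+Cj)$ on each set $y\nu_iK_N$. By the claim, all these derivatives vanish on $yN^+$, so $s$ vanishes there to order $\ge j$. Each $y\nu_iK_N$ has $d$ points at level $K'$, so we have imposed at most $Cd(W+j)^n$ linear conditions.
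\end{proof}

\begin{prop}\label{prop-upper}
For all $e\ge2$ and $D,R\ge1$, the rank of $\cE_{e,D}$ on $xB_R$ is at most $Cd_e(m^2DR)^n$.
\end{prop}
\begin{proof}
Let $r\geq1$ be the rank, and put $H=m^2DR$. Choose basic forms $s_1,\dots,s_r$ and elements $g_1,\dots,g_r\in B_R$ with
\[
\Delta=\det\bigl(s_i(\tilde xg_k)\bigr)\ne0 .
\]
Since $\log r\le CmD$, it follows from \eqref{eq-galois} and \eqref{eq-size} that
\begin{equation}\label{eq-trivial}
|\sigma\Delta|_u\le \exp(c_urH)\qquad\text{for all $\sigma$ and $u$.}
\end{equation}

Line bundles on $\bD$ are trivial. So $f$ lifts to $\tilde f:\bD\to\bL$ with $\tilde f(t_0)=\tilde x$, and $\|\tilde f(t)\|_w$ is bounded. Fix $\sigma$, put $\rho=\rho_x(\sigma)$, and consider the analytic function
\[
\Delta_\sigma(t)=\det\bigl(s_i(\tilde f(t)\rho g_k)\bigr).
\]
It takes the value $\sigma\Delta$ at $t_0$, and by \eqref{eq-size} it is bounded by $\exp(CrH)$ on $\bD$.

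The forms $z\mapsto s_i(z\rho)$ have level $\rho L_e\rho^{-1}$. Since $\rho$ normalizes $K_N$, this group meets $K_N$ in a subgroup of index $d_e$. Put $r_j=Cd_e(mD+j)^n$. By Lemma~\ref{lem-Hilbert}, after a change of basis all but $r_j$ of these forms vanish to order $\ge j$ at the points $y\rho g_k\rho^{-1}\in yN^+$. Hence $\Delta_\sigma$ vanishes to order at least $j(r-r_j)$ at $t=0$, and the Schwarz lemma gives
\[
\log|\sigma\Delta|_w\le CrH+j(r-r_j)\log|t_0|_w .
\]
This holds for every $\sigma$. By \eqref{eq-product} and \eqref{eq-trivial} we obtain $j(r-r_j)\le C_1rH$, with $C_1$ independent of $j$. Taking $j=\lceil2C_1H\rceil$ gives $r\le2r_j$.
\end{proof}

\subsection{Excursions into the cusps}
To apply Lemma~\ref{lem-interp}(b) we need points which are not far out in a cusp. The product formula supplies them.

\begin{lemma}\label{lem-cusp}
For every $g\in G(\bQ_\ell)$,
\[
\int_{\Gal_F}\eta\bigl(x\rho_x(\sigma)g\bigr)^{-c}\,d\sigma\le C(1+|g|).
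\]
\end{lemma}
\begin{proof}
Fix finitely many cusp forms of level $K$ over $F$ with no common zero on $S_K$. One of them, say $\varphi$, is nonzero at $\tilde xg$. By Lemma~\ref{lem-growth} we may apply \eqref{eq-product} to $\varphi(\tilde xg)$, with $H=1+|g|$, at the given complex place. The Petersson metric is $G(\bQ_\ell)$-invariant, so
\[
\int_{\Gal_F}\log\|\varphi(x\rho_x(\sigma)g)\|\,d\sigma\ge-C(1+|g|).
\]
Now use Lemma~\ref{lem-analytic}(a).
\end{proof}

\section{Lifting weakly special subvarieties}

\subsection{Rationality}
We begin with an expansion estimate.

\begin{lemma}\label{lem-expand}
Let $U$ be a fixed algebraic representation of $N$ with no nonzero invariants, and let $0\ne v\in U$. For either sign, the set of $k\in K_N$ with $\|a^{\pm R}kv\|\le\ell^{R/2}\|v\|$ has Haar probability measure at most $C\ell^{-cR}$, uniformly in $v$.
\end{lemma}
\begin{proof}
Let $\pi$ be the projection onto the sum of the eigenspaces expanded by $a^{\pm1}$. Then $\|a^{\pm R}v'\|\ge c\,\ell^R\|\pi v'\|$ for all $v'\in U$.

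The regular function $k\mapsto\pi(kv)$ on $N$ is not zero. Otherwise all weights of $\lambda$ on the subrepresentation generated by $v$ would have the same sign. Their sum is zero, so $\lambda$ would act trivially there, and hence so would $N$.

Since $N$ is connected, this function has finite order of vanishing at every point. Apply Weierstrass preparation, with $v$ as a parameter, on the compact set $K_N\times\{\|v\|=1\}$. It shows that $\|\pi(kv)\|\le\varepsilon\|v\|$ holds on a set of measure at most $C\varepsilon^c$. Take $\varepsilon=C\ell^{-R/2}$.
\end{proof}

\begin{prop}\label{prop-rational}
The subspace $\fn\subset\fg\otimes\bQ_\ell$ is defined over $\bQ$.
\end{prop}
\begin{proof}
Let $\cA\subset\End(V)\otimes\bQ_\ell$ be the span of $N^+$. Each element of $\cA$ acts by the same scalar on $v_0$ and on the trivial summand of $V$. Hence $\fn=\fg_\ell\cap\cA$, and it is enough to show that $\cA$ is defined over $\bQ$.

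Fix a large integer $A$. Let $R$ be large in terms of $A$, and put $e=AR$. In this proof the constants implied by $O(R)$ do not depend on $A$.

Let $\mu_0$ be the $K_N$-bi-invariant probability measure on $K_Na^RK_N$. By Lemma~\ref{lem-cusp}, Fubini's theorem and Markov's inequality, we can choose $\rho=\rho_x(\sigma)$ and $\eta=R^{-C}$ with the following property. If $\mu$ is the left translate of $\mu_0$ by $\rho$, then
\[
\cG=\{g\in\operatorname{supp}\mu:\ \eta(xg\theta)\ge\eta\ \text{ for all }\theta\in\Theta_e\}
\]
has measure $\mu(\cG)\ge1/2$.

For $g,g'\in\operatorname{supp}\mu$, write $g\sim g'$ if there is an element
\begin{equation}\label{eq-delta}
\delta=g\,k\,\kappa\,g'^{-1}\in\Gamma,\qquad k\in K(e),\quad\kappa\in K_N,\quad\disp(\delta)\le1 .
\end{equation}
This relation depends only on $gK_N$ and $g'K_N$. Such a $\delta$ has entries in $\bZ[1/\ell]$ which are bounded in $\bR$. Moreover $\nu=g\kappa g'^{-1}$ lies in $N^+$, and
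\begin{equation}\label{eq-close}
\|\nu\|\le\ell^{O(R)},\qquad\|\delta-\nu\|\le\ell^{O(R)-e},\qquad\delta\nu^{-1}\in K .
\end{equation}

\smallskip
\emph{Step 1: a rational approximation.}
Let $\cA_R\subset\End(V)$ be the $\bQ$-algebra generated by all the elements \eqref{eq-delta}, and let $q$ be its dimension. It has a basis consisting of words of length at most $(\dim V)^2$ in these elements. Let $\xi_R\in\bigwedge^q\End(V)$ be the wedge product of this basis. Its entries lie in $\bZ[1/\ell]$ and are bounded in $\bR$, so
\[
c\le\|\xi_R\|\le\ell^{O(R)} .
\]
By \eqref{eq-close},
\begin{equation}\label{eq-near}
\operatorname{dist}\bigl(\xi_R,\ \textstyle\bigwedge^q\cA\bigr)\le\ell^{O(R)-e}.
\end{equation}
In particular $q\le\dim\cA$.

Let $G$ act on $\bigwedge^q\End(V)$ through left multiplication. For $\delta$ as in \eqref{eq-delta} we have $\delta\xi_R=\chi(\delta)\xi_R$, where $\chi(\delta)=\det(\delta\,|\,\cA_R)$. This number is a unit of $\bZ[1/\ell]$, and its real absolute value is bounded above and below. Hence $|\chi(\delta)|_\ell\le C$.

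Let $U$ be the $N$-stable complement of the $N$-invariants in $\bigwedge^q\End(V)\otimes\bQ_\ell$, and let $\xi_R'$ be the component of $\xi_R$ in $U$. We claim that
\begin{equation}\label{eq-claim}
\|\xi_R'\|<\ell^{-e/2}\qquad\text{for all large }R .
\end{equation}
In Steps 2 and 3 we suppose that this fails for one large $R$, and derive a contradiction.

\smallskip
\emph{Step 2: few pairs are related.}
By \eqref{eq-close} and our supposition, $\|\nu\xi_R'\|\le C\|\xi_R'\|$ for every $\nu$ as above.

Fix $g'$. For each coset $gK_N$ with $g\sim g'$ choose $\delta$, $\kappa$ and $\nu$, and send $gK_N$ to the coset
\[
K_N\nu g'=K_Ng\kappa\subset\operatorname{supp}\mu .
\]
This map has bounded fibers. Indeed, if $K_N\nu_1=K_N\nu_2$, then by \eqref{eq-close} the element $\delta_1\delta_2^{-1}$ lies in $\Gamma\cap K$ and has displacement at most $2$, which leaves boundedly many possibilities. Also $\delta$ determines $gK=\delta g'K$, and hence $gK_N$.

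The support of $\mu$ has as many left $K_N$-cosets as right $K_N$-cosets, because $N^+$ is unimodular. Therefore
\[
\mu\{g:g\sim g'\}\le C\,\mu\{g'':\ \|g''g'^{-1}\xi_R'\|\le C\|\xi_R'\|\}.
\]
Now integrate over $g'$. The element $g''g'^{-1}$ is distributed as $\rho k_1a^Rk_2a^{-R}k_3\rho^{-1}$, with the $k_i$ independent and uniform in $K_N$. Here $\rho$ preserves $U$ and the norm. Two applications of Lemma~\ref{lem-expand} give
\begin{equation}\label{eq-rare}
(\mu\times\mu)\{g\sim g'\}\le C\ell^{-cR}.
\end{equation}

\smallskip
\emph{Step 3: many separated points.}
Call $g,g'\in\cG$ \emph{neighbors} if there is $\delta\in\Gamma\cap gL_eg'^{-1}$ with $\disp(\delta)<\eta/2$. By Lemma~\ref{lem-level}, neighbors satisfy $g\sim g'$.

Suppose that $g'k_1$ and $g'k_2$, with $k_i\in K_N$, are both neighbors of $g$, by means of $\delta_1$ and $\delta_2$. Then $\delta_1\delta_2^{-1}\in gKg^{-1}$. So $\delta_1=\delta_2$ by \eqref{eq-inj}, and $k_1^{-1}k_2\in L_e$. Together with \eqref{eq-rare}, this shows that the pairs of neighbors have measure at most
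\[
\varepsilon=C\ell^{-cR}/d_e .
\]

Remove from $\cG$ the points whose neighbors have measure $>4\varepsilon$. What remains has measure at least $1/4$. In it, choose a maximal subset $\Omega$ in which no two distinct elements are neighbors. Then $|\Omega|\ge1/(16\varepsilon)$. Also $\log|\Omega|\le CR$ by Lemma~\ref{lem-level}, because the elements of $\Omega$ lie in distinct $L_e$-cosets.

By Lemma~\ref{lem-interp}(b), for some $D\le R^C$ the rank of $\cE_{e,D}$ on $x\Omega$ is at least $c\,d_e\ell^{cR}$. But $x\Omega\subset\sigma(xB_{CR})$, and $\cE_{e,D}$ is defined over $F$. So Proposition~\ref{prop-upper} bounds the same rank by $d_eR^C$. This contradiction proves \eqref{eq-claim}.

\smallskip
\emph{Step 4: the approximations stabilize.}
Since $K_N$ is Zariski dense in $N$, we can fix a basis of $\cA$ consisting of elements $\nu\in K_N$. By \eqref{eq-claim}, $\|\nu\xi_R-\xi_R\|\le\ell^{-e/2}$. As $1\in\cA_R$, we have $\nu\wedge\nu\xi_R=0$. Hence
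\[
\operatorname{dist}(\nu,\cA_R\otimes\bQ_\ell)=\frac{\|\nu\wedge\xi_R\|}{\|\xi_R\|}\le C\ell^{-e/2}.
\]
Thus $q\ge\dim\cA$ for large $R$. So $q=\dim\cA$, and $\bigwedge^q\cA$ is a line.

By \eqref{eq-near}, the $2\times2$ minors of the pair $(\xi_R,\xi_{R+1})$ have $\ell$-adic absolute value at most $\ell^{O(R)-AR}$. They lie in $\bZ[1/\ell]$ and are bounded in $\bR$, so they vanish. The line $\bQ\xi_R$ is therefore eventually constant, and by \eqref{eq-near} it spans $\bigwedge^q\cA$. Hence $\cA$ is defined over $\bQ$.
\end{proof}

\subsection{The Hodge property}
By Proposition~\ref{prop-rational} we may now regard $N$ and $\widetilde N$ as groups over $\bQ$. Choose compact open subgroups $U^\ell\subset\widetilde N(\bA_f^\ell)$ and $U_\ell\subset\widetilde N(\bQ_\ell)$ which map into $bK^\ell b^{-1}$ and $K_N$, and which are products over the $\bQ$-simple factors. Put $\Gamma_N=\widetilde N(\bQ)\cap U^\ell$. For $\delta\in\Gamma_N$ we have
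\begin{equation}\label{eq-move}
[\delta h,b,g]=x\,\delta^{-1}g .
\end{equation}
By strong approximation, $\Gamma_N$ is dense in the connected group $\widetilde N(\bR)$.

We need this density with a rate, and we use the following form of adelic mixing \cite[Thms.~1.11, 3.20, 3.25]{GMO}. Let $H$ be simply connected and almost $\bQ$-simple. Let $\psi_1,\psi_2$ be smooth, compactly supported real functions on $H(\bQ)\backslash H(\bA)$, invariant under a fixed compact open subgroup of $H(\bA_f)$. Then for $g\in H(\bQ_\ell)$ and the invariant probability measure,
\begin{equation}\label{eq-mixing}
\Bigl|\int\psi_1(zg)\psi_2(z)\,dz-\int\psi_1\int\psi_2\Bigr|\le C\|g\|^{-c}\,\mathcal S(\psi_1)\,\mathcal S(\psi_2),
\end{equation}
where $\mathcal S$ is a fixed $L^2$-Sobolev norm.

\begin{lemma}\label{lem-dense}
Fix $C_2>0$. Let $R$ be large, and let $g\in N^+$ satisfy $\eta(xg)\ge R^{-C_2}$. Then the set $\{\delta\in\Gamma_N:\delta^{-1}g\in B_R\}$ is $\ell^{-cR}$-dense in a fixed compact neighborhood of $1$ in $\widetilde N(\bR)$.
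\end{lemma}
\begin{proof}
Let $t$ be a point of that neighborhood, and let $\tilde g\in\widetilde N(\bQ_\ell)$ lift $g$. Let $O$ be the ball of radius $\varepsilon=\ell^{-cR}$ about $1$ in $\widetilde N(\bR)$. Let $\psi_1$ and $\psi_2$ be the $\widetilde N(\bQ)$-periodizations of standard bump functions supported in
\[
tO\times\tilde gU_\ell\times U^\ell\qquad\text{and}\qquad O\times U_\ell\times U^\ell .
\]
We take the bump functions to be products over the $\bQ$-simple factors. By \eqref{eq-inj}, translates of either support can overlap only by the finite center. So $\psi_1$ and $\psi_2$ have integrals at least $\varepsilon^C$ and Sobolev norms at most $\varepsilon^{-C}$, factor by factor.

Apply \eqref{eq-mixing} in each factor to $\lambda(\ell)^{R'}$, where $R'=\lfloor R/|a|\rfloor$. If the constant in the definition of $\varepsilon$ is small enough, the main term dominates. So there is $\delta\in\Gamma_N$ with real component in $tOO^{-1}$ and with $\delta^{-1}\tilde g\in U_\ell\lambda(\ell)^{R'}U_\ell$. The image of the last set lies in $B_R$.
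\end{proof}

\begin{lemma}\label{lem-small}
Let $\phi$ be holomorphic and bounded by $1$ on the polydisc of radius $2$ in $\bC^q$. If $\phi$ vanishes on an $\varepsilon$-dense subset of $[-1,1]^q$, then $|\phi(0)|\le C\exp(-c\,\varepsilon^{-1/2})$.
\end{lemma}
\begin{proof}
The Taylor polynomial $P$ of degree $<k$ differs from $\phi$ by at most $2^{1-k}$ on the cube. By Markov's inequality for derivatives of polynomials,
\[
\sup|P|\le2^{1-k}+Ck^2\varepsilon\sup|P|,
\]
where the suprema are over the cube. Take $k=\lfloor c\,\varepsilon^{-1/2}\rfloor$, and note that $\phi(0)=P(0)$.
\end{proof}

\begin{prop}\label{prop-Hodge}
The group $N$ is normalized by $h$.
\end{prop}
\begin{proof}
Put $\cN=N(\bR)^+h$. Let $Z$ be the Zariski closure of the image of $[\cN,b,1]$ in $S_K(\bC)$. It is irreducible, because $\cN$ is a connected real analytic manifold. Choose $h_1\in\cN$ above a smooth point of $Z$. Let $\widetilde Z\subset X$ be the connected component through $h_1$ of the preimage of the smooth locus of $Z$.

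Let $\Pi\subset\Gamma\cap K$ be the stabilizer of $\widetilde Z$, and let $M$ be the identity component of its Zariski closure. By the theorem of Deligne and Andr\'e (see \cite{And} and \cite[\S3]{Moo}), $M$ is semisimple, it is normalized by $h_1$, and $\widetilde Z\subset M(\bR)^+h_1$.

Suppose first that $M\subset N$. Then $\cN$ and $M(\bR)^+h_1$ have the same tangent space at $h_1$. So $\Lie N(\bR)$ is the sum of $\Lie M(\bR)$ and a subspace centralized by $h_1$. Thus $h_1$ normalizes $N$, and so does its $N(\bR)$-conjugate $h$. From now on we suppose that $M\not\subset N$, and we derive a contradiction.

\smallskip
\emph{Step 1: the rank on the whole orbit.}
Since $M$ is semisimple, the closure of $\Pi$ in $K$ contains an open subgroup of $M(\bQ_\ell)$. As $\Lie M$ does not kill $v_0$, the orbit $\Pi v_0$ takes at least $c\,\ell^e$ values modulo $\ell^e$. Hence $\Pi$ meets at least $c\,\ell^e$ cosets of $K(e)K_N$ in $K$. By Lemma~\ref{lem-level}, the set $[h_1,b,\Pi K_N]$ therefore has at least $c\,\ell^ed_e$ points at level $L_e$. They all lie in one fiber over $S_K$.

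Suppose that a form $s$ vanishes on $xN^+$, and let $k\in K_N$. By \eqref{eq-move} and the density of $\Gamma_N$, the form $z\mapsto s(zk)$ vanishes on $[\cN,b,1]$. At each finite level, the Zariski closure of this set is an irreducible component of the preimage of $Z$, and so it contains $[\widetilde Z,b,1]\supset[h_1,b,\Pi]$. Thus $s$ vanishes on $[h_1,b,\Pi K_N]$. By Lemma~\ref{lem-interp}(a), the rank of $\cE_{e,D_0}$ on $xN^+$ is at least $c\,\ell^ed_e$.

\smallskip
\emph{Step 2: a late jump in the rank.}
Let $e$ be large, and let $r(R)$ be the rank of $\cE_{e,D_0}$ on $xB_R$. For $R_0=\lfloor\ell^{e/(2n)}\rfloor$, Proposition~\ref{prop-upper} gives
\[
r(R_0)\le Cd_e\,m^{2n}\,\ell^{e/2}.
\]
This is smaller than the rank found in Step 1. So $r(R+1)>r(R)$ for some $R\ge R_0$. Put $r=r(R)$. Then $m\le C\log R$ and $r\le C^m\le R^C$.

Choose basic forms $s_0,\dots,s_r$, elements $g_1,\dots,g_r\in B_R$ and $g_0\in B_{R+1}$ with
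\[
\Delta=\det\bigl(s_i(\tilde xg_k)\bigr)_{0\le i,k\le r}\ne0 .
\]
By \eqref{eq-galois} and \eqref{eq-size},
\begin{equation}\label{eq-jump}
|\sigma\Delta|_u\le\exp(c_uR^C)\qquad\text{for all $\sigma$ and $u$.}
\end{equation}

\smallskip
\emph{Step 3: extrapolation.}
Given $\sigma$, put $\rho=\rho_x(\sigma)$ and $g=\rho g_0\rho^{-1}\in N^+$. In the determinant $\sigma\Delta=\det(s_i(\tilde x\rho g_k))$, replace the point $\tilde x\rho g_0$ by $z\rho$. This defines a cusp form $s_\sigma(z)$ of weight $mD_0$ with
\[
s_\sigma(\tilde xg)=\sigma\Delta .
\]
Its Petersson norm is at most $\exp(R^C)$ everywhere, because basic forms of this weight have Petersson norm at most $C^m$. It vanishes on $xB_R$, because the rank of $\cE_{e,D_0}$ on $xB_R\rho=\sigma(xB_R)$ is $r$.

By Lemma~\ref{lem-cusp}, we have $\eta(xg)=\eta(x\rho g_0)\ge R^{-C}$ for all $\sigma$ in a set of measure at least $1/2$. Take such a $\sigma$. Write $\tilde x=[\tilde h,b,1]$, with $\tilde h$ in the total space of $\omega^{-1}$ over $X$. The group $G(\bC)$ acts on $\omega^{-1}$ over the compact dual of $X$. So
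\[
\phi(v)=s_\sigma\bigl([\exp(v)\tilde h,b,g]\bigr)
\]
is holomorphic on a fixed neighborhood of $0$ in $\Lie N(\bC)$, and it is bounded there by $\exp(R^C)$. By \eqref{eq-move} and Lemma~\ref{lem-dense}, $\phi$ vanishes on an $\ell^{-cR}$-dense set of real points near $0$. After a fixed rescaling, Lemma~\ref{lem-small} gives
\[
\log|\sigma\Delta|=\log|\phi(0)|\le R^C-c\,\ell^{cR}.
\]
This holds on a set of $\sigma$ of measure at least $1/2$, and \eqref{eq-jump} holds for all $\sigma$. As $R\to\infty$ with $e$, we obtain a contradiction with \eqref{eq-product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-B}]
By Lemma~\ref{lem-reduce} we may work in the setting of \S\ref{sub-setup}. By Proposition~\ref{prop-rational}, $\fn$ is spanned by a subspace of $\fg=\fg_x$. By Proposition~\ref{prop-Hodge} this subspace is stable under $h$, so it is a sub-Hodge structure.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-A}}
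We return to the notation of the introduction.

Suppose that $\tau$ is an isogeny from $x=[h,b,g]$ to $y=[h',b',g']$. Then $\gamma=g'\tau g^{-1}$ preserves $\fg$, so it lies in $G(\bQ)$, and it carries $h$ to $h'$. Hence $y\tau=[h,\gamma^{-1}b',g]$. So $x$ is itself a Hecke translate of $y\tau$ away from $\ell$, and (a) and (b) hold.

Conversely, assume (a) and (b), and let $y'$ be the translate of $y\tau$ given by (b). Then $\fg_{y'}=\Ad(\tau)^{-1}\fg_y$, and $\rho_{y'}=\rho_x$ on an open subgroup. Consider the datum $(G\times G,X\times X)$ and the diagonal subalgebra $\fn\subset\fg_\ell\oplus\fg_\ell$. The points $(x,y')$ and $(y',y')$ are congruent. The algebra $\fn$ is Hodge at $(y',y')$, and it is preserved by the Galois representation of $(x,y')$ on an open subgroup.

By Theorem~\ref{thm-B}, $\fn$ is spanned by a sub-Hodge structure of $\fg_x\oplus\fg_{y'}$. Its two projections are morphisms of Hodge structures which become bijective over $\bQ_\ell$, so they are isomorphisms. Thus the identity of $\fg_\ell$ induces an isomorphism of Hodge structures $\fg_x\to\fg_{y'}$. This says that $\tau$ is an isogeny from $x$ to $y$. \qed

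\end{document}
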